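\documentclass[12pt,leqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\xlat}{\mathsf{X}}
\newcommand{\ylat}{\mathsf{Y}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\den}{den}

\swapnumbers
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}

\title[Siegel transforms and convex bodies]{Moment Inequalities for Siegel Transforms\\ and Lattice Points in Convex Bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

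\begin{document}

\begin{abstract}
Let $B\subseteq\R^d$, $d\geq5$, be any convex body with the origin in its interior. We prove that almost every unimodular lattice has $\vol(RB)+O(R^{(d-1)/2+\delta_d+\varepsilon})$ points in $RB$, where $\delta_d=\min(\frac14,\frac2{d-4})$. For almost every symplectic lattice of dimension $d=2n\geq8$ we obtain the error $O(R^{n-1/4+\varepsilon})$. Both bounds save a power over the exponent $d/2$ of Schmidt and Kelmer--Yu, and the first is within $O(1/d)$ of the best possible exponent. The main tool is a Rosenthal-type inequality for higher moments of Siegel transforms.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}

Let $\xlat_d=\SL(d,\Z)\backslash\SL(d,\R)$ and $\ylat_{2n}=\Sp(2n,\Z)\backslash\Sp(2n,\R)$ be the spaces of unimodular and of symplectic lattices. We write $\mu$ for the invariant probability measure on either space, and put $d=2n$ in the second case. For a lattice $\Lambda$, a function $f$ and a set $B$ in $\R^d$, let
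\[
\Theta_f(\Lambda)=\sum_{v\in\Lambda\setminus\{0\}}f(v),\qquad E(\Lambda,B)=\#(\Lambda\cap B)-\vol(B).
\]
The second moment of the Siegel transform $\Theta_f$ was computed over $\xlat_d$ by Rogers \cite{Rog55}. Over $\ylat_{2n}$ it was studied by Athreya--Konstantoulas \cite{AK16}, determined by Kelmer--Yu \cite{KY21}, and made explicit by Holm--Kim \cite{HK26}. The best known use of these formulas is the following counting theorem.

\begin{theorem}[{\cite[Theorem 1]{Sch60}, \cite[Theorem 3]{KY21}}]\label{thm:schmidt}
Let $d\geq3$, and let $\mathcal B$ be a nested family of Borel sets of finite volume. For almost every $\Lambda$ in $\xlat_d$, and for almost every $\Lambda$ in $\ylat_{2n}$,
\[
E(\Lambda,B)=O\bigl(\vol(B)^{1/2}\log^2\vol(B)\bigr)\qquad(B\in\mathcal B,\ \vol(B)\to\infty).
\]
\end{theorem}

For the dilates $RB$ of a convex body this gives $O(R^{d/2+\varepsilon})$. More is expected. When $B$ is a ball, a classical theorem of Landau shows that the error is $\Omega(R^{(d-1)/2})$ for every lattice (see \cite{IKKN06}), and G\"otze \cite{Got98} conjectured that it is $O(R^{(d-1)/2+\varepsilon})$ for almost every lattice. The conjecture is supported by mean square bounds over lattices at a fixed radius \cite{Hol13,Kel17}. For polytopes, Skriganov \cite{Skr98} showed that the generic error is only a power of $\log R$. For curved bodies in dimension $d\geq5$, including the ball, we know of no published bound with an exponent below $d/2$.

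The loss comes from the need to treat all radii at once. There are at least $R$ essentially different radii in $[R,2R]$, and a union bound based on the second moment therefore costs a factor $R^{1/2}$. A $k$-th moment should cost only $R^{1/k}$. However, the higher moment formulas are infinite sums of multilinear integrals, and they have to be estimated with cancellation. For a general convex body, stationary phase is not available for this purpose.

\subsection{This work}

By a \emph{convex body} we mean a compact convex set with nonempty interior. No smoothness or curvature is assumed.

\begin{theorem}\label{thm:main}
Let $B\subseteq\R^d$ be a convex body with the origin in its interior, and let $\varepsilon>0$.
\begin{enumerate}
\item If $d\geq5$, then for almost every $\Lambda\in\xlat_d$ and all $R\geq1$,
\[
E(\Lambda,RB)\ll_{\Lambda,B,\varepsilon}R^{\frac{d-1}2+\delta_d+\varepsilon},\qquad\delta_d=\min\Bigl(\frac14,\frac2{d-4}\Bigr).
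\]
\item If $d=2n\geq8$, then for almost every $\Lambda\in\ylat_{2n}$ and all $R\geq1$,
\[
E(\Lambda,RB)\ll_{\Lambda,B,\varepsilon}R^{n-\frac14+\varepsilon}.
\]
\end{enumerate}
\end{theorem}

When $B$ is a ball, these are bounds for the remainder in Weyl's law on almost every flat torus and on almost every principally polarized abelian variety.

The proof rests on an inequality for arbitrary functions. Write $e(t)=\exp(2\pi it)$ and $\widehat f(\xi)=\int f(x)e(-x\cdot\xi)\,dx$, and put
\[
\|f\|_*=\max\bigl(\|f\|_2,\ \|f\|_\infty,\ \|\widehat f\,\|_\infty\bigr).
\]

\begin{theorem}\label{thm:moment}
Every bounded, compactly supported Borel function $f:\R^d\to\C$ satisfies
\[
\Bigl(\int|\Theta_f|^k\,d\mu\Bigr)^{1/k}\ll_d\|f\|_*
\]
in each of the following cases:
\begin{enumerate}
\item over $\xlat_d$, when $k$ is even and $k<d/2$;
\item over $\xlat_d$, when $k=4$ and $d\geq5$;
\item over $\ylat_{2n}$, when $k=4$ and $n\geq4$.
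\end{enumerate}
\end{theorem}

\begin{remark}
The model for Theorem \ref{thm:moment} is Rosenthal's inequality \cite{Ros70}. For a sum over a Poisson process it bounds all centered moments in terms of $\|f\|_2$ and $\|f\|_\infty$. A lattice sum can also be large because a vector of the dual lattice lands where $\widehat f$ is large. The theorem says that, for moments of the stated orders, this is the only additional effect.
\end{remark}

Theorem \ref{thm:main} does not extend from dilates to all nested families of convex bodies.

\begin{proposition}\label{prop:nested}
For $d\geq5$ there is a nested family of origin-symmetric parallelepipeds $P\subseteq\R^d$ such that, for almost every $\Lambda\in\xlat_d$ and almost every $\Lambda\in\ylat_{2n}$,
\[
\limsup_{\vol(P)\to\infty}\frac{|E(\Lambda,P)|}{\sqrt{\vol(P)\log\vol(P)}}>0.
\]
\end{proposition}

\begin{remark}
We do not reach the conjectured exponent $(d-1)/2$ in any fixed dimension. Over $\ylat_{2n}$ we prove Theorem \ref{thm:moment} only for $k=4$. Its extension to a larger even $k$ would replace $n-\frac14$ by $n-\frac12+\frac1k$, with no other change to the argument.
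\end{remark}

\section{Basics}

\subsection{The first moment and duality}

We use the form $\omega(z,z')=x\cdot y'-y\cdot x'$, where $z=(x,y)$ and $z'=(x',y')$ lie in $\R^n\times\R^n$. On both spaces we have Siegel's formula $\int\Theta_f\,d\mu=\int f$ for integrable Borel functions $f$ \cite{Sie45,KY21}. Both measures are preserved by the map sending $\Lambda$ to its dual lattice $\Lambda^*$.

\subsection{The formulas of Rogers and Weil}\label{sec:formulas}

For a subspace $W\subseteq\Q^k$ of dimension $r$, fix a $k\times r$ matrix whose columns form a basis of $W\cap\Z^k$. Its rows are linear forms $L_1,\dots,L_k$ in $r$ variables, which we apply to $z=(z_1,\dots,z_r)\in(\R^d)^r$. Its $r\times r$ minors $m_A$, indexed by the $r$-element sets $A\subseteq\{1,\dots,k\}$, are coprime integers that determine $W$.

Let $\Phi$ be a Schwartz function on $(\R^d)^k$. For $k<d$, Rogers' formula \cite{Rog55} states that
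\begin{equation}\label{eq:rogers}
\int_{\xlat_d}\sum_{v\in\Lambda^k}\Phi(v)\,d\mu=\sum_WI_W,\qquad I_W=\int_{(\R^d)^r}\Phi(L_1z,\dots,L_kz)\,dz .
\end{equation}
Here $W$ runs over all subspaces of $\Q^k$, and $W=0$ contributes $\Phi(0)$.

For $k\leq n$, the symplectic counterpart is a case of the Siegel--Weil formula \cite[Th\'eor\`eme 5]{Wei65}. It is the absolutely convergent expansion
\begin{equation}\label{eq:weil}
\int_{\ylat_{2n}}\sum_{v\in\Lambda^k}\Phi(v)\,d\mu=\sum_{W,\beta}I_{W,\beta},
\end{equation}
where $\beta$ runs over the skew-symmetric rational $r\times r$ matrices, and
\[
I_{W,\beta}=\nu(\beta)^{-n}\int_{(\R^{2n})^r}\Phi(L_1z,\dots,L_kz)\,e\Bigl(\sum_{i<j}\beta_{ij}\omega(z_i,z_j)\Bigr)dz,
\qquad\nu(\beta)=[\Z^r+\beta\Z^r:\Z^r].
\]

Let us indicate how \eqref{eq:weil} is read off from Weil's adelic statement. His convergence condition is $2n>2k-2$, and at the finite places we take the indicator function of the integral points. His Eisenstein series is a sum over the maximal isotropic subspaces $\ell$ of the split quadratic space $\Q^k\oplus\Q^k$. These correspond to the pairs $(W,\beta)$, with $W$ the projection of $\ell$ to the first summand. The factor $\nu(\beta)^{-n}$ is the integral over the finite places. We will also write $I_\ell$ for $I_{W,\beta}$.

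We call the exchange of the $i$-th coordinates of the two summands a \emph{swap}. In the Weil representation it acts by the Fourier transform with respect to $\omega$ in the $i$-th variable, and this transform fixes our functions at the finite places. Hence applying a swap to $\ell$ has the same effect on $I_\ell$ as applying this Fourier transform to $\Phi$.

When $k=2$, Siegel's formula shows that the terms with $r\leq1$ account for the linearly dependent pairs. Thus
\begin{equation}\label{eq:pairs}
\int_{\ylat_{2n}}\sum_{\substack{v_1,v_2\in\Lambda\\ \text{independent}}}\Phi(v_1,v_2)\,d\mu
=\sum_{t\in\Q}\den(t)^{-2n}\int\Phi(z_1,z_2)\,e\bigl(t\omega(z_1,z_2)\bigr)\,dz,
\end{equation}
where $\den(t)$ is the denominator of $t$. For a product $\Phi=f_1\otimes f_2$ this is the Fourier form of the second moment formula of Holm--Kim \cite{HK26}.

\subsection{A reduction}\label{sec:reduction}

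Let $f$ be as in Theorem \ref{thm:moment}. Convolving $f$ with a nonnegative approximate identity gives functions $f_j\in C_c^\infty$ with $\|f_j\|_*\leq\|f\|_*$ and $f_j\to f$ in $L^1$. By Siegel's formula $\Theta_{f_j}\to\Theta_f$ in $L^1(\mu)$, so Fatou's lemma reduces the theorem to Schwartz functions. Adding the term $f(0)$ to $\Theta_f$ changes it by at most $\|f\|_*$.

It therefore suffices to show that the right-hand sides of \eqref{eq:rogers} and \eqref{eq:weil} are $O_d(1)$ whenever
\begin{equation}\label{eq:normal}
\Phi=f_1\otimes\dots\otimes f_k,\qquad f_i\text{ Schwartz},\qquad\|f_i\|_*\leq1.
\end{equation}
This class of functions is preserved by swaps and by permutations of the variables.

\subsection{Outline}

Sections \ref{sec:X} and \ref{sec:Y} prove Theorem \ref{thm:moment}. To apply it to a convex body, we must discard the frequencies at which $\widehat\one_{rB}$ is large for some $r\asymp R$. Section \ref{sec:fourier} gives a maximal estimate which shows that these frequencies have very small volume, so that a generic dual lattice avoids them. Theorem \ref{thm:main} is deduced in Section \ref{sec:dilates}, and Proposition \ref{prop:nested} is proved in Section \ref{sec:nested}.

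\section{Moments over $\xlat_d$}\label{sec:X}

\subsection{A single term}

Assume \eqref{eq:normal} and fix $W$. Let $A$ be the set of $j$ for which $L_j$ is not in the span of $L_1,\dots,L_{j-1}$. Let $A'$ be the set of $j$ for which $L_j$ is not in the span of $L_{j+1},\dots,L_k$. Both sets index bases, so $m_A$ and $m_{A'}$ are nonzero integers.

\begin{lemma}\label{lem:transfer}
We have $|I_W|\leq|m_Am_{A'}|^{-d/2}$.
\end{lemma}

\begin{proof}
We insert the functions one at a time, as in the transfer matrix method, and keep track of an $L^2$ norm.

Let $E$ be the space of real linear forms in $r$ variables, with standard volume element $\epsilon\in\bigwedge^rE$. For a subspace $C\subseteq E$ put $C^\sharp=\mathrm{Hom}(C,\R^d)$. A volume element $c=b_1\wedge\dots\wedge b_s$ of $C$ defines a Lebesgue measure $\lambda_c$ on $C^\sharp$, through the coordinates $y\mapsto(y(b_1),\dots,y(b_s))$. If $C=0$, then $c$ is a nonzero real number and $\lambda_c$ is a point mass of size $|c|^d$. Signs of volume elements play no role below.

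Suppose that $U+V=E$, and that $U$ and $V$ carry volume elements $u$ and $v$. Then $C=U\cap V$ has a unique volume element $c$ for which one can write
\[
u=c\wedge\alpha,\qquad v=c\wedge\alpha',\qquad\epsilon=c\wedge\alpha\wedge\alpha'.
\]
If $L\in V\setminus U$ and we replace $(U,u)$ by $(U+\R L,u\wedge L)$, then $(C,c)$ is replaced by $(C+\R L,c\wedge L)$. To see this, choose $\alpha'$ with $L$ as one of its factors. The same holds with the roles of $U$ and $V$ exchanged.

Let $U_j$ be the span of $L_1,\dots,L_j$, with volume element $u_j=\bigwedge_{i\in A,\,i\leq j}L_i$. Let $V_j$ be the span of $L_{j+1},\dots,L_k$, with volume element $\bigwedge_{i\in A',\,i>j}L_i$. The pair $(U_j,V_j)$ gives an intersection $(C_j,c_j)$, and the pair $(U_j,V_{j-1})$ gives an intersection $(C_j',c_j')$ containing $L_j$. By the previous paragraph,
\[
(C_j',c_j')=\begin{cases}(C_{j-1}\oplus\R L_j,\ c_{j-1}\wedge L_j)&\text{if }j\in A,\\ (C_{j-1},c_{j-1})&\text{if }j\notin A,\end{cases}
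\]
and also
\[
(C_j',c_j')=\begin{cases}(C_j\oplus\R L_j,\ c_j\wedge L_j)&\text{if }j\in A',\\ (C_j,c_j)&\text{if }j\notin A'.\end{cases}
\]

Push the finite measure $\prod_{i\leq j}f_i(y(L_i))\,d\lambda_{u_j}(y)$ forward from $U_j^\sharp$ to $C_j^\sharp$, and let $\Psi_j$ be its density with respect to $\lambda_{c_j}$. The push-forward of the same measure to $(C_j')^\sharp$ has density $\Psi_{j-1}\cdot f_j(y(L_j))$ with respect to $\lambda_{c_j'}$. So $\Psi_j$ is obtained from $\Psi_{j-1}$ in one of four ways.
\begin{enumerate}
\item If $j\notin A\cup A'$, we multiply by $f_j(y(L_j))$. This operation has norm at most $\|f_j\|_\infty$ on $L^2$.
\item If $j\in A\setminus A'$, we take the tensor product with $f_j$. This has norm $\|f_j\|_2$.
\item If $j\in A'\setminus A$, we integrate one variable against $f_j$. This has norm at most $\|f_j\|_2$.
\item If $j\in A\cap A'$, then $C_{j-1}$ and $C_j$ are two complements of $L_j$ in $C_j'$. A basis $(b_i)$ of $C_j$ therefore corresponds to a basis $(b_i-a_iL_j)$ of $C_{j-1}$, and this correspondence carries $c_j$ to $c_{j-1}$. In these coordinates,
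\[
\Psi_j(y_1,\dots,y_s)=\int_{\R^d}\Psi_{j-1}(y_1-a_1t,\dots,y_s-a_st)f_j(t)\,dt.
\]
This is a Fourier multiplier with symbol $\widehat f_j(\sum a_i\xi_i)$, so its norm is at most $\|\widehat f_j\|_\infty$.
\end{enumerate}
It follows that $\|\Psi_k\|_2\leq\|\Psi_0\|_2$.

At the two ends we have $C_0=C_k=0$, with $c_0=m_{A'}$ and $c_k=m_A$. Hence $\Psi_0=|m_{A'}|^{-d}$ has norm $|m_{A'}|^{-d/2}$, while $\Psi_k=I_W$ has norm $|I_W|\,|m_A|^{d/2}$. This proves the lemma.
\end{proof}

\subsection{Summation for $k<d/2$}

We may reorder the forms $L_i$ separately for each $W$. Put first the rows of a minor of largest absolute value $H(W)$. Then Lemma \ref{lem:transfer} gives
\begin{equation}\label{eq:height}
|I_W|\leq H(W)^{-d/2}.
\end{equation}
There are $O_k(T^k)$ subspaces of $\Q^k$ with $H(W)\leq T$ \cite{Sch68}. So \eqref{eq:rogers} is $O_d(1)$ when $k<d/2$. This proves Theorem \ref{thm:moment}(1).

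\subsection{Summation for $k=4$}

Let $d\geq5$. Only finitely many $W$ have a single nonzero minor, and we set them aside.

Suppose $r=1$ or $r=3$. We can order the rows so that $m_A$ and $m_{A'}$ are the two largest of the four minors. These $W$ contribute
\[
\ll\sum_{a\geq b\geq1}b^2(ab)^{-d/2}<\infty.
\]

Suppose $r=2$. Then $m_{12}m_{34}-m_{13}m_{24}+m_{14}m_{23}=0$. Let $T$ be the largest absolute value of these three products. If $T>0$, we can take $A$ and $A'$ complementary, and we get $|I_W|\leq T^{-d/2}$. There are three cases.

If all three products are nonzero, the divisor bound shows that $O(T_0^{2+\varepsilon})$ subspaces have $T\leq T_0$. The sum converges.

If exactly two are nonzero, the third pair of minors consists of $0$ and an integer $t$. Combining our bound with \eqref{eq:height} gives $|I_W|\leq(T\max(1,|t|))^{-d/4}$. Each pair $(T,t)$ occurs $O(T^\varepsilon)$ times, so the sum converges.

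If all three vanish, then at most three minors are nonzero, and the two largest have the form $m_{ab},m_{ac}$. An ordering that begins with $b,a$ and ends with $c$ has $A=\{a,b\}$ and $A'=\{a,c\}$. The sum converges as it did for $r=1$.

This proves Theorem \ref{thm:moment}(2).

\section{The fourth moment over $\ylat_{2n}$}\label{sec:Y}

Throughout this section $k=4$, $n\geq4$, and \eqref{eq:normal} holds.

\subsection{Spinor coordinates}

A maximal isotropic subspace $\ell\subseteq\Q^4\oplus\Q^4$ is determined by its pure spinor \cite[Chapter III]{Che54}. We normalize the spinor to be a primitive integer vector $(p_S)$, indexed by the subsets $S\subseteq\{1,2,3,4\}$. We use the following standard facts.
\begin{enumerate}
\item The sets $S$ with $p_S\neq0$ all have the same parity. The swap at $i$ replaces $p_S$ by $\pm p_{S\triangle\{i\}}$. Permutations of the variables permute the coordinates up to sign.
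\item In the even case, $p_\varnothing p_{1234}=p_{12}p_{34}-p_{13}p_{24}+p_{14}p_{23}$.
\item We have $p_\varnothing\neq0$ exactly when $W=\Q^4$. In that case $\beta_{ij}=p_{ij}/p_\varnothing$, and the Pfaffian of $\beta$ is $p_{1234}/p_\varnothing$. The skew Smith normal form then gives $\nu(\beta)=p_\varnothing^2$.
\item If $p_\varnothing=0$ and some $p_{ij}\neq0$, then $\dim W=2$, and conversely. In that case the $p_{ij}$ are proportional, up to sign, to the complementary minors of $W$.
\end{enumerate}

Each $\ell$ thus has four products $p_Sp_{S^c}$, one for each complementary pair of the relevant parity. A signed sum of them vanishes. Let $m(\ell)\in\{0,2,3,4\}$ be the number of nonzero products, and let $T(\ell)$ be their largest absolute value. Neither quantity is changed by swaps or permutations.

After swaps, we may assume that any chosen nonzero coordinate is $q=p_\varnothing$. Then
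\begin{equation}\label{eq:chart}
I_\ell=q^{-2n}\int\prod_{i=1}^4f_i(z_i)\,e\Bigl(\frac1q\sum_{i<j}p_{ij}\omega(z_i,z_j)\Bigr)dz.
\end{equation}
We attach to \eqref{eq:chart} the graph on $\{1,2,3,4\}$ whose edges are the pairs $ij$ with $p_{ij}\neq0$.

\subsection{Estimates for oscillatory integrals}

Suppose a vertex $j$ lies on at most one edge. Integrating over $z_j$ produces a value of $\widehat f_j$. This factor is bounded by $1$ and depends on at most one other variable. So the vertex can be removed without increasing the $L^2$ norms of the remaining functions.

For an edge and for a triangle we have, when $abc\neq0$,
\begin{gather}
\Bigl|\int g_1(z_1)g_2(z_2)\,e\bigl(a\omega(z_1,z_2)\bigr)dz\Bigr|\leq|a|^{-n}\|g_1\|_2\|g_2\|_2,\label{eq:edge}\\
\Bigl|\int\prod_{i=1}^3g_i(z_i)\,e\bigl(a\omega(z_1,z_2)+b\omega(z_1,z_3)+c\omega(z_2,z_3)\bigr)dz\Bigr|\ll|abc|^{-n/2}\prod_{i=1}^3\|g_i\|_2.\label{eq:triangle}
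\end{gather}
The first bound follows from Plancherel's theorem. For the second, dilate the three variables to reduce to $|a|=|b|=|c|=1$, which produces the factor $|abc|^{-n/2}$. Write $z_i=(x_i,y_i)$ and integrate over the $y_i$. The result is
\[
\int h_1(x_1,ax_2+bx_3)\,h_2(x_2,-ax_1+cx_3)\,h_3(x_3,-bx_1-cx_2)\,dx,
\]
where $h_i$ is a partial Fourier transform of $g_i$. The three linear maps have kernels in the directions $(0,b,-a)$, $(c,0,a)$ and $(c,-b,0)$, whose determinant is $2abc\neq0$. In coordinates along these directions, \eqref{eq:triangle} is the Loomis--Whitney inequality.

Next, write $\pi_1=p_{12}p_{34}$, $\pi_2=-p_{13}p_{24}$ and $\pi_3=p_{14}p_{23}$. Apply Plancherel's theorem to \eqref{eq:chart}, with the variables split into $(z_1,z_2)$ and $(z_3,z_4)$. This gives $|I_\ell|\leq|\pi_2+\pi_3|^{-n}$. The other two splittings give the bounds $|\pi_1+\pi_3|^{-n}$ and $|\pi_1+\pi_2|^{-n}$. One of these three sums has absolute value at least $\frac23T(\ell)$. Therefore
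\begin{equation}\label{eq:cut}
|I_\ell|\ll T(\ell)^{-n}\qquad\text{whenever }m(\ell)>0.
\end{equation}

\subsection{Contribution from $m=4$}

Three of the products determine the fourth. By the divisor bound, $O(T_0^{3+\varepsilon})$ of these $\ell$ have $T(\ell)\leq T_0$. Since $n\geq4$, \eqref{eq:cut} shows that they contribute $O(1)$.

\subsection{Contribution from $m=2$}

After swaps and a permutation, we have $T=|qp_{1234}|=|p_{12}p_{34}|\neq0$. Besides $12$ and $34$, the graph has at most one edge from $\{13,24\}$ and at most one from $\{14,23\}$. Any two such edges meet, so we may assume $p_{23}=p_{24}=0$. Remove the vertex $2$.

If $p_{13}p_{14}\neq0$, then \eqref{eq:triangle} gives $|I_\ell|\ll|qp_{13}p_{14}p_{34}|^{-n/2}$. If only $p_{13}$ is nonzero, we also remove the vertex $4$, and \eqref{eq:edge} gives $|I_\ell|\leq|qp_{13}|^{-n}$. The case where only $p_{14}$ is nonzero is the same. Taking a weighted geometric mean with \eqref{eq:cut}, we find in every case that
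\[
|I_\ell|\ll\bigl(T\max(1,|p_{13}|)\max(1,|p_{14}|)\bigr)^{-n/3}.
\]
Each triple $(T,p_{13},p_{14})$ occurs $O(T^\varepsilon)$ times, and $n/3>1$. The contribution is $O(1)$.

\subsection{Contribution from $m=0$}

Here $p_{1234}=0$ in \eqref{eq:chart}, and any two edges meet. So the graph is empty, a star, or a triangle.

The empty graph gives finitely many terms, each bounded by $1$. For a star, keep the edge with the largest $|p_{ij}|$ and remove the other two vertices. Then \eqref{eq:edge} gives $|I_\ell|\leq(|q|\max|p_{ij}|)^{-n}$. At most three $p_{ij}$ are nonzero, so this is summable for $n\geq4$. For a triangle, say on $\{1,2,3\}$, \eqref{eq:triangle} gives $|I_\ell|\ll|qp_{12}p_{13}p_{23}|^{-n/2}$, which is also summable.

\subsection{Contribution from $m=3$}

In this case one coordinate is not controlled by $T$, so \eqref{eq:cut} cannot be summed. We will sum over that coordinate before estimating.

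After swaps, the vanishing product is $p_\varnothing p_{1234}$, and all six $p_{ij}$ are nonzero. The terms with $p_\varnothing=p_{1234}=0$ contribute $O(1)$ by \eqref{eq:cut}, since $O(T_0^{2+\varepsilon})$ of them have $T\leq T_0$. Swapping all four variables exchanges $p_\varnothing$ and $p_{1234}$. It therefore remains to bound the sum of the terms with $p_\varnothing=0$.

These terms are the pairs $(W,\beta)$ in which $W$ is a plane with six nonzero minors and $\beta_{12}=t$ is any rational number. For fixed $W$, formula \eqref{eq:pairs} gives
\[
\sum_\beta I_{W,\beta}=\int_{\ylat_{2n}}\sum_{\substack{v\in\Lambda^2\\ \text{independent}}}\ \prod_{i=1}^4f_i(L_iv)\,d\mu .
\]
By Cauchy--Schwarz this is at most $(J_{12}J_{34})^{1/2}$ in absolute value, where $J_{ij}$ is the same integral with summand $g_i(L_iv)g_j(L_jv)$ and $g_i=|f_i|^2$. Apply \eqref{eq:pairs} again and change variables:
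\[
J_{ij}=|m_{ij}|^{-2n}\sum_{t\in\Q}\den(t)^{-2n}\int g_i(z)g_j(z')\,e\Bigl(\frac{t}{m_{ij}}\omega(z,z')\Bigr)dz\,dz'.
\]
We have $\|g_i\|_1\leq1$ and $\|g_i\|_2\leq1$. So the integral is at most $1$, and for $t\neq0$ it is at most $\min(1,|m_{ij}/t|^n)\leq|m_{ij}/t|^2$ by \eqref{eq:edge}. Hence $J_{ij}\ll|m_{ij}|^{2-2n}$.

The same argument applies to the other two pairings of the indices. Writing $T_W$ for the largest of $|m_{12}m_{34}|$, $|m_{13}m_{24}|$ and $|m_{14}m_{23}|$, we obtain
\[
\Bigl|\sum_\beta I_{W,\beta}\Bigr|\ll T_W^{1-n}.
\]
There are $O(T_0^{2+\varepsilon})$ such planes with $T_W\leq T_0$, and $n-1\geq3$. So this contribution is also $O(1)$. The proof of Theorem \ref{thm:moment} is complete.

\section{The Fourier transform of a convex body along rays}\label{sec:fourier}

\subsection{Setup}

Let $B\subseteq\R^d$ be a convex body with the origin in its interior. Implied constants in this section depend only on $d$ and on the radii of two balls about the origin, one inside $B$ and one containing it. Our goal is the following estimate.

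\begin{proposition}\label{prop:maximal}
For $\lambda\geq2$,
\[
\int_{\lambda\leq|\eta|\leq2\lambda}\ \sup_{1/2\leq s\leq4}|\widehat\one_B(s\eta)|^2\,d\eta\ll\frac{\log^2\lambda}{\lambda}.
\]
\end{proposition}

Maximal estimates of this type go back to Randol \cite{Ran69} and Svensson \cite{Sve71} for sufficiently smooth bodies. For arbitrary convex bodies, the decay in spherical mean square is due to Podkorytov \cite{Pod91} in the plane and to Brandolini--Hofmann--Iosevich \cite{BHI03} in general. We include a full proof of the version we need. By approximation, we may assume that $\partial B$ is smooth.

\subsection{Away from the normal directions}

The $L^2$ mass of an indicator function with finite perimeter at frequencies of size $Q$ is $O(Q^{-1})$. For a convex body, one gains another factor $Q^{-1}$ in directions that are not normal to the boundary.

\begin{lemma}\label{lem:local}
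Let $K$ be a convex body with smooth boundary, and let $|\xi_0|\asymp1$. Let $\chi$ be smooth, supported in a ball of radius $O(1)$, with derivatives of each order bounded by $O(1)$. Suppose that at each point of $\partial K\cap\supp\chi$ the normal makes an angle $\gg1$ with both $\xi_0$ and $-\xi_0$. Then there is $c_0\gg1$ such that the $c_0$-neighborhood $U$ of the segment $[\xi_0/2,4\xi_0]$ satisfies
\[
\int_{QU}|\widehat{\chi\one_K}|^2\ll Q^{-2}\qquad(Q\geq1).
\]
\end{lemma}

\begin{proof}
Choose a smooth function $m$ equal to $1$ on $U$ and supported in the $2c_0$-neighborhood of the segment. Let $\widehat\kappa(\eta)=m(\eta/Q)$ and $u=\chi\one_K$. Clearly $\|\kappa*u\|_\infty\ll1$. By Plancherel's theorem it is enough to prove that $\|\kappa*u\|_1\ll Q^{-2}$.

Write $\kappa=\dv b$, where $\widehat b(\eta)=m(\eta/Q)\,\eta/(2\pi i|\eta|^2)$. Let $\mathbf n$ be the outer normal and $\sigma$ the surface measure. Then
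\[
\kappa*u(x)=\int_Kb(x-y)\cdot\nabla\chi(y)\,dy-\int_{\partial K}\chi(y)\,\mathbf n(y)\cdot b(x-y)\,d\sigma(y).
\]
Each component of $b$ is in turn the divergence of a vector field of $L^1$ norm $O(Q^{-2})$, and $\one_K\nabla\chi$ has total variation $O(1)$. So the first term has $L^1$ norm $O(Q^{-2})$.

For the second term, put $\eta_{\mathbf n}=\eta-(\eta\cdot\mathbf n)\mathbf n$. If $c_0$ is small, then $|\eta_{\mathbf n}|\gg Q$ on the support of $\widehat b$, for all unit vectors $\mathbf n$ near those that occur. Define a vector field $a(\,\cdot\,;\mathbf n)$ by
\[
\widehat a(\eta;\mathbf n)=\bigl(\mathbf n\cdot\widehat b(\eta)\bigr)\frac{\eta_{\mathbf n}}{2\pi i|\eta_{\mathbf n}|^2}.
\]
It is orthogonal to $\mathbf n$, and $\dv a=\mathbf n\cdot b$. Both $a(z;\mathbf n)$ and its first derivatives in $\mathbf n$ are $O(Q^{d-2}(1+Q|z|)^{-d-1})$.

The field $y\mapsto\chi(y)\,a(x-y;\mathbf n(y))$ is tangent to $\partial K$, so its surface divergence has integral zero. The principal curvatures are nonnegative, so the derivative of $\mathbf n$ is bounded by their sum $H$. It follows that the second term is
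\[
\ll\int_{\partial K\cap\supp\chi}(1+H(y))\,Q^{d-2}(1+Q|x-y|)^{-d-1}\,d\sigma(y).
\]
The map $(y,t)\mapsto y+t\mathbf n(y)$, $0\leq t\leq1$, is injective and has Jacobian at least $1+tH$. Hence the integral of $1+H$ over $\partial K\cap\supp\chi$ is $O(1)$. Integrating over $x$ finishes the proof.
\end{proof}

\subsection{Caps}

For $\xi\in\R^d$ define
\[
D_\xi(x)=\max_{y\in B}\xi\cdot(y-x),\qquad w(\xi)=\max_BD_\xi\asymp|\xi|,\qquad C(\xi)=\{x\in B:D_\xi(x)\leq1\}.
\]
The cap $C(\xi)$ defines a norm $\|\zeta\|_\xi=\max\{\zeta\cdot(x-y):x,y\in C(\xi)\}$. Part (2) of the next lemma is the familiar mean square bound for caps (compare \cite{BHI03}). Its proof follows the idea of the cap coverings of B\'ar\'any--Larman \cite{BL88}.

\begin{lemma}\label{lem:caps}
\begin{enumerate}
\item Let $w(\xi)\geq1$ and $\|\xi'-\xi\|_\xi\leq c\leq\frac1{10}$. Then $|D_{\xi'}-D_\xi|\leq c(2+D_\xi)$ on $B$. Moreover, the norms $\|\cdot\|_\xi$ and $\|\cdot\|_{\xi'}$ agree within a factor $2$, and $|\xi'-\xi|\ll c|\xi|$.
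\item For $T>0$ we have $\int_{|\xi|\geq T}\vol(C(\xi))^2\,d\xi\ll T^{-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose $p\in B$ with $D_\xi(p)=0$. For $a\geq1$, convexity gives
\begin{equation}\label{eq:dilatecap}
\{x\in B:D_\xi(x)\leq a\}\subseteq p+a(C(\xi)-p).
\end{equation}
Hence $|(\xi'-\xi)\cdot(x-p)|\leq c\max(1,D_\xi(x))$ on $B$. This implies $0\leq D_{\xi'}(p)\leq c$, and the first assertion follows. It shows that $C(\xi')$ lies between the dilates of $C(\xi)$ about $p$ by the factors $\frac12$ and $2$, which gives the second assertion. For the third, note that $C(\xi)$ contains $p+(B-p)/w(\xi)$, and hence a ball of radius $\gg1/|\xi|$.

(2) For $x$ in the interior of $B$, let $N(x)=\{\xi:D_\xi(x)\leq1\}$, the polar body of $B-x$. By John's theorem, $C(\xi)$ contains an ellipsoid $z+\mathcal E$ with center $z$ and volume $\asymp\vol C(\xi)$. If $x\in z+\frac12\mathcal E$, then $x+\frac12\mathcal E\subseteq B$, so $\vol N(x)\ll1/\vol C(\xi)$. Such a point $x$ also satisfies $\xi\in N(x)$ and $\dist(x,\partial B)\leq1/|\xi|$. Therefore
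\[
\int_{|\xi|\geq T}\vol(C(\xi))^2\,d\xi\ll\int_{\substack{x\in B\\ \dist(x,\partial B)\leq1/T}}\int_{N(x)}\frac{d\xi}{\vol N(x)}\,dx\ll\frac1T.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{prop:maximal}}

We may assume that $\lambda$ is large. Choose a power of two $Q_0\asymp\lambda$ such that $w(\eta)\geq10Q_0$ whenever $|\eta|\geq\lambda/2$. Let $\psi:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. With $Q$ running over powers of two, we have the partition of unity
\[
1=\sum_\pm\psi(D_{\pm\eta})+\sum_\pm\sum_{2\leq Q\leq Q_0}\Bigl[\psi\Bigl(\frac{D_{\pm\eta}}Q\Bigr)-\psi\Bigl(\frac{2D_{\pm\eta}}Q\Bigr)\Bigr]+\Bigl[1-\sum_\pm\psi\Bigl(\frac{D_{\pm\eta}}{Q_0}\Bigr)\Bigr].
\]
It splits $\widehat\one_B(s\eta)$ into $O(\log\lambda)$ pieces. It suffices to prove the bound $O(\lambda^{-1})$ for each of them.

The first two pieces are $O(\vol C(\pm\eta))$, so Lemma \ref{lem:caps}(2) applies to them. Each bracket has the form $g_\xi(D_\xi)$, where $\xi=\pm\eta/Q$, and $Q=Q_0$ for the last bracket. The real function $g_\xi$ has uniformly bounded derivatives of each order. It is supported in $[\frac12,\min(A,w(\xi)-\frac12)]$ for a constant $A$. Fix one bracket and put
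\[
F(\xi)=\sup_{1/2\leq s\leq4}\Bigl|\int_Bg_\xi(D_\xi(x))\,e(-sQ\xi\cdot x)\,dx\Bigr|
\]
for $\lambda\leq Q|\xi|\leq2\lambda$, and $F(\xi)=0$ otherwise.

For a small constant $c$, let $\mathcal C(\xi_0)=\{\xi:\|\xi-\xi_0\|_{\xi_0}\leq c\}$. We claim that for $\lambda/2\leq Q|\xi_0|\leq4\lambda$,
\begin{equation}\label{eq:cell}
\frac1{\vol\mathcal C(\xi_0)}\int_{\mathcal C(\xi_0)}F^2\ll\vol(C(\xi_0))^2\,Q^{-d-1}.
\end{equation}

Both sides scale in the same way under an affine change of $x$, together with the dual change of $\xi$. So we may assume that $C(\xi_0)$ lies between the balls of radii $1$ and $d$ about the origin. Then $\|\cdot\|_{\xi_0}$ is comparable to the Euclidean norm, and $|\xi_0|\asymp1$ because $\|\xi_0\|_{\xi_0}=1$.

Let $a=\min(A+1,w(\xi_0))$. By \eqref{eq:dilatecap}, the part of $B$ where $D_{\xi_0}\leq a$ has diameter $O(1)$. If $c$ is small and $\xi\in\mathcal C(\xi_0)$, then Lemma \ref{lem:caps}(1) shows that $g_\xi(D_\xi)\one_B$ is supported in
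\[
\{x\in B:\tfrac13\leq D_{\xi_0}(x)\leq a-\tfrac13\}.
\]
Choose a smooth cutoff $\chi$ at unit scale that equals $1$ on this set and is supported where $\frac14\leq D_{\xi_0}\leq a-\frac14$.

Take $p,p'\in B$ with $D_{\xi_0}(p)=0$ and $D_{\xi_0}(p')=a$. At a point $y\in\partial B\cap\supp\chi$ we have
\[
\mathbf n\cdot(p-y)\leq0,\quad\xi_0\cdot(p-y)\geq\tfrac14,\qquad\mathbf n\cdot(p'-y)\leq0,\quad-\xi_0\cdot(p'-y)\geq\tfrac14 .
\]
So $\mathbf n$ makes an angle $\gg1$ with $\pm\xi_0$, and Lemma \ref{lem:local} applies.

Now $g_\xi(D_\xi)\one_B$ is the product of $\chi\one_B$ and $g_\xi(D_\xi)\chi$. The Fourier transform of the second factor decays rapidly, uniformly in $\xi$. By Cauchy--Schwarz, for any large fixed $N$,
\[
F(\xi)^2\ll\int\bigl(1+\dist(\zeta,Q[\xi/2,4\xi])\bigr)^{-N}\,|\widehat{\chi\one_B}(\zeta)|^2\,d\zeta .
\]
Integrate the weight over $\xi\in\mathcal C(\xi_0)$. The distance is at most $\rho$ only when $\xi$ is within $2\rho/Q$ of the line $\R\zeta$, so the result is $O(Q^{1-d})$ for every $\zeta$. If $c$ is small compared with $c_0$, the result is $O(Q^{-N})$ for $\zeta\notin QU$. Lemma \ref{lem:local} now gives \eqref{eq:cell}.

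Return to the original coordinates, and let $\lambda\leq Q|\xi|\leq2\lambda$. By Lemma \ref{lem:caps}(1), every $\xi_0$ with $\|\xi_0-\xi\|_\xi\leq c/2$ lies in the range of \eqref{eq:cell}, and satisfies $\xi\in\mathcal C(\xi_0)$ and $\vol\mathcal C(\xi_0)\asymp\vol\mathcal C(\xi)$. Integrating \eqref{eq:cell} over $\xi_0$ and using Lemma \ref{lem:caps}(2), we obtain
\[
\int F(\xi)^2\,d\xi\ll Q^{-d-1}\int_{|\xi_0|\geq\lambda/(2Q)}\vol(C(\xi_0))^2\,d\xi_0\ll Q^{-d}\lambda^{-1}.
\]
Since $d\eta=Q^d\,d\xi$, this is the required bound. \qed

\section{Application: dilates of a convex body}\label{sec:dilates}

\subsection{Setup}

Let $k\geq4$ be an exponent for which Theorem \ref{thm:moment} holds on the space under consideration. We will show that almost every $\Lambda$ satisfies
\begin{equation}\label{eq:goal}
\sup_{R\leq r\leq2R}|E(\Lambda,rB)|\ll_{\Lambda,B,\varepsilon}R^{\frac{d-1}2+\frac1k+\varepsilon},
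\end{equation}
as $R$ runs over the powers of two.

Fix a smooth $\varphi\geq0$ with integral $1$, supported in $B\cap(-B)$. Put $\rho=R^{-(d-1)/2}$ and $\varphi_\rho=\rho^{-d}\varphi(\cdot/\rho)$. By convexity,
\[
\one_{(r-\rho)B}*\varphi_\rho\leq\one_{rB}\leq\one_{(r+\rho)B}*\varphi_\rho .
\]
Poisson summation bounds the left-hand side of \eqref{eq:goal} by
\begin{equation}\label{eq:poisson}
O(R^{\frac{d-1}2})+\sup_{3R/4\leq r\leq3R}\Bigl|\sum_{w\in\Lambda^*\setminus\{0\}}\widehat\varphi(\rho w)\,\widehat\one_{rB}(w)\Bigr|.
\end{equation}

Insert a smooth dyadic partition of unity $\chi(w/M)$, where $0\leq\chi\leq1$ and $\chi$ is supported in $\frac12\leq|w|\leq2$. For fixed $\Lambda$ and large $R$, the terms with $M<1/\log R$ are empty. The terms with $M>R^{d-1}$ contribute $O_\Lambda(1)$, by the rapid decay of $\widehat\varphi$. We are left with the $O(\log R)$ values
\[
1/\log R\leq M\leq R^{d-1}.
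\]
For these, put $a_M=R^{(d-1)/2}M^{-1/2}$, so that $a_M\geq1$.

\subsection{Removing the large Fourier coefficients}

Let $m_R(w)=\sup_{R/2\leq r\leq4R}|\widehat\one_{rB}(w)|$. Since $\widehat\one_{rB}(w)=r^d\,\widehat\one_B(rw)$, Proposition \ref{prop:maximal} gives
\begin{equation}\label{eq:mR}
\int_{M/2\leq|w|\leq2M}m_R(w)^2\,dw\ll a_M^2\log^2R.
\end{equation}
Hence the set
\[
\Xi_{R,M}=\{w:M/2\leq|w|\leq2M,\ m_R(w)>a_M\log^4R\}
\]
has volume $O(\log^{-6}R)$. The sum of these volumes over all our $M$ and $R$ is finite. By Siegel's formula and the Borel--Cantelli lemma, almost every $\Lambda^*$ avoids all the sets $\Xi_{R,M}$ once $R$ is large.

For such a lattice, the $M$-th part of the sum in \eqref{eq:poisson} equals $\Theta_{F_r}(\Lambda^*)$, where
\[
F_r(w)=\chi(w/M)\,\widehat\varphi(\rho w)\,\widehat\one_{rB}(w)\,\bigl(1-\one_{\Xi_{R,M}}(w)\bigr).
\]
Let $R/2\leq r\leq4R$. We have $\|F_r\|_2\ll a_M\log R$ by \eqref{eq:mR}, and $\|F_r\|_\infty\leq a_M\log^4R$ by construction.

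To bound $\widehat F_r$, first omit the last factor of $F_r$. What remains is the Fourier transform of the convolution of $\one_{rB}$ with a kernel of $L^1$ norm $O(1)$, and this convolution is $O(1)$. Restoring the last factor changes the function by at most $\vol(\Xi_{R,M})^{1/2}\cdot O(a_M\log R)\ll a_M$ in $L^1$. Thus $\|\widehat F_r\|_\infty\ll a_M$, and Theorem \ref{thm:moment} yields
\begin{equation}\label{eq:fixedr}
\int|\Theta_{F_r}(\Lambda^*)|^k\,d\mu(\Lambda)\ll(a_M\log^4R)^k .
\end{equation}

\subsection{The supremum over the radius}

The function $G(r)=r^{-d}\Theta_{F_r}(\Lambda^*)$ is a finite linear combination of the functions $r\mapsto\widehat\one_B(rw)$ with $|w|\leq2M$. It therefore extends to all of $\R$, has spectrum in an interval $[-CM,CM]$, and is $O_\Lambda(1+M^d)$.

Consequently $G$ equals its convolution with $M\kappa(M\,\cdot)$, for a fixed Schwartz function $\kappa$. H\"older's inequality and the rapid decay of $\kappa$ give
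\[
\sup_{3R/4\leq r\leq3R}|\Theta_{F_r}(\Lambda^*)|\ll Z_{R,M}(\Lambda)+O_\Lambda(1),
\qquad Z_{R,M}=\Bigl(M\int_{R/2}^{4R}|\Theta_{F_r}(\Lambda^*)|^k\,dr\Bigr)^{1/k}.
\]
By \eqref{eq:fixedr},
\[
\|Z_{R,M}\|_{L^k(\mu)}\ll R^{\frac{d-1}2+\frac1k}M^{\frac1k-\frac12}\log^4R\leq R^{\frac{d-1}2+\frac1k}\log^5R.
\]

\subsection{Conclusion}

Sum over $M$, and apply Markov's inequality and the Borel--Cantelli lemma. For almost every $\Lambda$ we obtain $\sum_MZ_{R,M}\leq R^{(d-1)/2+1/k+\varepsilon}$ for all large dyadic $R$. This proves \eqref{eq:goal}.

Over $\ylat_{2n}$ we take $k=4$. Over $\xlat_d$ we take the larger of $4$ and the greatest even integer below $d/2$. The latter is at least $(d-4)/2$, so $1/k\leq\delta_d$. Theorem \ref{thm:main} follows. \qed

\section{Nested parallelepipeds}\label{sec:nested}

\subsection{Setup}

We prove Proposition \ref{prop:nested} by tilting one pair of faces as the parallelepiped grows. For large $j$ let $R=4^j$, $h=\sqrt j\,R^{1-d/2}$ and $N=\lfloor R/(2h)\rfloor$. For integers $0\leq a<N$ and real $0\leq\tau\leq h$, put
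\[
P_j(a,\tau)=\Bigl\{x:\ |x_i|\leq R\text{ for }i<d,\quad\Bigl|x_d-\frac{ah}Rx_1\Bigr|\leq R+2ah+\tau\Bigr\}.
\]
We have $P_j(a,h)\subseteq P_j(a+1,0)$, and all these sets lie between the cubes $[-R,R]^d$ and $[-4R,4R]^d$. So together they form a nested family.

Let $\Xi_{j,a}$ be the set of $w\in\R^d$ such that
\[
\frac2h\leq w_d<\frac4h,\qquad\Bigl|\frac{w_1}{w_d}+\frac{ah}R\Bigr|<\frac h{100dR},\qquad\Bigl|\frac{w_i}{w_d}\Bigr|<\frac h{100dR}\quad(1<i<d).
\]
These bounded sets are pairwise disjoint, since $1/h$ at least doubles when $j$ increases by one. Each has volume $\asymp(hR^{d-1})^{-1}$, so their total volume for a given $j$ is $\asymp1/j$. The sum over $j$ diverges. By Theorem \ref{thm:schmidt}, almost every $\Lambda^*$ meets infinitely many of them.

\subsection{Conclusion}

Suppose $w\in\Lambda^*\cap\Xi_{j,a}$. If $v\in\Lambda$ has $|v_i|\leq R$ for $i<d$, then $w_d(v_d-ahv_1/R)$ is within $\frac1{25}$ of the integer $w\cdot v$.

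As $\tau$ runs over $[0,h]$, the number $w_d(R+2ah+\tau)$ covers an interval of length at least $2$. So it stays at distance at least $\frac14$ from $\Z$ on some interval $[\tau,\tau']$ of length $1/(2w_d)\geq h/8$. The set $P_j(a,\tau')\setminus P_j(a,\tau)$ then contains no point of $\Lambda$, although its volume is $\gg hR^{d-1}=\sqrt j\,R^{d/2}$.

Hence one of these two parallelepipeds has $|E(\Lambda,P)|\gg\sqrt j\,R^{d/2}$. Since $\vol(P)\asymp R^d$ and $j\asymp\log\vol(P)$, this proves Proposition \ref{prop:nested}. \qed

\end{document}
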